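\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Membrane model on a percolation cluster]{The membrane model and $m$th-Laplace fields on a percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the clamped Gaussian field of the $m$th power of the Laplacian on the infinite cluster of bond percolation in $\mathbb{Z}^d$, for all $m\geq1$, $d\geq2$ and $p_c<p<1$. The case $m=2$ is the membrane model. For almost every cluster, the rescaled field converges to the continuum clamped field, and for $d<2m$ its maximum converges as well. For $d\geq2m$ the maximum in a domain of diameter $N$ has exact order $(\log N)^{\gamma}$, where $\gamma=\frac{m+1}{2}+\frac{(m-1)d}{2(d-1)}$. In particular, the maximum of the four-dimensional membrane model has order $(\log N)^{13/6}$ for every $p_c<p<1$, while it has order $\log N$ for $p=1$. The log-correlated behaviour of its extremes is therefore destroyed by any positive density of missing bonds.
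\end{abstract}

\maketitle

\section{Introduction}

We consider the Gaussian field $\varphi_N$ with law proportional to
\begin{equation}\label{model}
\exp\Big(-\frac12\sum_{x\in\calC}\varphi(x)\,(\calL^m\varphi)(x)\Big)\prod_{x\in D_N}d\varphi(x),
\qquad \varphi=0\ \text{ on }\calC\setminus D_N .
\end{equation}
Here $\calC$ is the infinite cluster of Bernoulli bond percolation on $\mathbb{Z}^d$ with $d\geq2$ and $p_c<p<1$, and $\calL\geq0$ is its graph Laplacian. The order $m$ is a positive integer, and $D_N=\calC\cap ND$ for a bounded Lipschitz domain $D$.

On the full lattice, the membrane model ($m=2$) is well understood. Cipriani, Dan and Hazra \cite{CDH} identified its scaling limit, and for $d=2,3$ the limit of its maximum. For $d\geq5$ the maximum has order $\sqrt{\log N}$ and Gumbel fluctuations \cite{CCH}. In the critical dimension $d=4$ the field is log-correlated. Kurt \cite{Kurt} found the leading term of the maximum, which has order $\log N$, and Schweiger \cite{Schweiger} proved that the recentred maximum converges in law. Much less is known in a random medium. Chiarini and Ruszel \cite{CR} obtained scaling limits of free and bi-Laplacian fields for uniformly elliptic conductances on a torus. On percolation clusters, the known results on extremes concern the free field ($m=1$). Abe's estimates of resistances and cover times \cite{Abe} correspond to a maximum of order $\log N$ in every dimension. Schweiger and Zeitouni \cite{SZ} proved that in the critical dimension $d=2$ the free field on the cluster stays in the log-correlated class when $p$ is close to $1$. This leaves the question whether the same is true for the other standard log-correlated interface, the four-dimensional membrane model. We know of no earlier result on the maximum of \eqref{model} for $m\geq2$.

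We answer this question negatively for every $p_c<p<1$, and we find the order of the maximum $M_N=\max_{\calC}\varphi_N$ for all $m$ and $d$. In short, for almost every cluster,
\begin{align*}
&M_N\asymp(\log N)^{\gamma},\qquad \gamma=\frac{m+1}{2}+\frac{(m-1)d}{2(d-1)}, &&\text{if } d\geq2m,\\
&N^{d/2-m}M_N\ \text{ converges in law}, &&\text{if } d<2m.
\end{align*}
The precise statements are Theorem~\ref{thm_high} and Theorem~\ref{thm_low}. The anomalous exponent is invisible at the macroscopic scale: by Theorem~\ref{thm_limit}, the scaling limit is the usual clamped field in every dimension. We do not identify the constant in front of $(\log N)^\gamma$.

The exponent comes from traps in which long pipes separate large droplets. A pipe of length $\log N$ and a droplet of volume $(\log N)^{d/(d-1)}$ both occur with a probability that is a power of $N$. Their combination gives a much larger variance than a pipe alone when $m\geq2$. A chain of $m+1$ droplets leaves enough freedom to satisfy the $m$ clamping conditions at the point where the trap is attached. For the matching upper bound we use the level set argument of Benjamini and Kozma \cite{BK} (see also \cite{LMS}) and Grigor'yan's passage from Faber--Krahn inequalities to heat kernel bounds \cite{Grigoryan}. The use of Chebyshev-type polynomials in $\calL$ to control supports goes back to Carne \cite{Carne}.

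Section 2 sets up the model and lists the percolation estimates that we use. Section 3 treats the maximum for $d\geq2m$. Section 4 proves the scaling limit, and section 5 treats the maximum for $d<2m$.

\section{The model}

We first fix notation. Then we give examples in section~\ref{sec_examples} and state known results in section~\ref{sec_known}.

Let $\mathbb{P}$ be the percolation measure and $\theta=\mathbb{P}(0\in\calC)$. We write $x\sim y$ if $x$ and $y$ are joined by an open edge, and $\dist$ for the graph distance on $\calC$. We put
\[
\calL u(x)=\sum_{y\sim x}\big(u(x)-u(y)\big),\qquad \langle u,v\rangle=\sum_{x\in\calC}u(x)v(x).
\]
The spectrum of $\calL$ lies in $[0,4d]$. For a finite set $A\subset\calC$, let $\partial A$ be the set of open edges with exactly one endpoint in $A$. Let $\calL_A$ be the Laplacian with zero values outside $A$, and let $G_A=\calL_A^{-1}$. We assume $0\in D\subset(-1,1)^d$ and set $\Lambda=\calC\cap[-2N,2N]^d$.

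\begin{definition}
For a fixed cluster, $\varphi_N$ is the centred Gaussian field \eqref{model}. Expectation and variance with respect to this field are denoted by $\bfE$ and $\Var$.
\end{definition}

The variances are given by
\begin{equation}\label{var}
\Var\langle\varphi_N,f\rangle=\sup_u\big(2\langle u,f\rangle-\langle u,\calL^mu\rangle\big)
=\sup_{u\neq0}\frac{\langle u,f\rangle^2}{\langle u,\calL^mu\rangle},
\end{equation}
where $u$ runs over the functions supported in $D_N$. For such $u$ and $N>m$ we have $\calL^mu=\calL_\Lambda^mu$. Hence
\begin{equation}\label{dom}
\Var\langle\varphi_N,f\rangle\leq\langle f,\calL_\Lambda^{-m}f\rangle\qquad\text{for all } f:\Lambda\to\mathbb{R}.
\end{equation}

\subsection{Examples}\label{sec_examples}
\begin{itemize}
\item $m=1$. The energy is $\|\nabla\varphi\|^2$, and $\gamma=1$ for all $d\geq2$.
\item $m=2$. The energy is $\|\calL\varphi\|^2$, and $\gamma=\frac32+\frac{d}{2(d-1)}$ for $d\geq4$. In the critical dimension, $\gamma=13/6$.
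\item $m=3$. The energy is $\|\nabla\calL\varphi\|^2$, and $\gamma=2+\frac{d}{d-1}$ for $d\geq6$. In the critical dimension, $\gamma=16/5$.
\end{itemize}

\subsection{Known results on supercritical percolation}\label{sec_known}
The following facts hold for all $d\geq2$ and $p>p_c$. The constants depend on $d$ and $p$.

\smallskip
\noindent(P1) \emph{Isoperimetry} \cite[Theorem A.1]{BBHK}. Almost surely, for all large $R$, every connected set $A\subset\calC\cap[-R,R]^d$ with $|A|\geq(C\log R)^{d/(d-1)}$ satisfies $|\partial A|\geq c|A|^{1-1/d}$.

\smallskip
\noindent(P2) \emph{Graph distance} \cite{AP}. We have $\mathbb{P}(x,y\in\calC,\ \dist(x,y)>C|x-y|)\leq Ce^{-c|x-y|}$.

\smallskip
\noindent(P3) \emph{Density} \cite{DS,Pisztora}. If $Q$ is a lattice cube of side $s$, then $\mathbb{P}(|\calC\cap Q|\leq\theta|Q|/2)\leq Ce^{-cs}$.

\smallskip
\noindent(P4) \emph{Half-space} \cite{GM}. With positive probability, $0$ is joined to infinity by an open path in $\{x_d\geq0\}$.

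\smallskip
\noindent(P5) \emph{Homogenization} \cite{Faggionato}. Put $\langle u,v\rangle_N=(\theta N^d)^{-1}\langle u,v\rangle$, $A_N=N^2\calL$ and $f_N=f(\cdot/N)$. There is $\sigma>0$ such that, with $\mathcal{A}=-\sigma^2\Delta$ on $L^2(\mathbb{R}^d)$, almost surely, for all $f\in C_c(\mathbb{R}^d)$ and $a>0$,
\[
\langle f_N,f_N\rangle_N\to\|f\|_{L^2}^2,\qquad
\langle f_N,(a+A_N)^{-1}f_N\rangle_N\to(f,(a+\mathcal{A})^{-1}f)_{L^2}.
\]

\noindent(P6) \emph{Poincar\'e inequality} \cite[Section 2]{Barlow}. There are random radii $R_x$ with $\mathbb{P}(x\in\calC,\ R_x\geq n)\leq C\exp(-cn^c)$ such that, for $R\geq R_x$, the graph balls $B(x,R)$ satisfy
\[
\min_{a\in\mathbb{R}}\sum_{y\in B(x,R)}(u(y)-a)^2\leq CR^2\sum_{y\sim y'\in B(x,CR)}(u(y)-u(y'))^2\qquad\text{for all }u.
\]

\section{The maximum for $d\geq2m$}

We bound the Green's function in Lemma~\ref{lem_green} and the heat kernel in Lemma~\ref{lem_heat}. These two lemmas hold for all $d\geq2$. Then we construct traps in Lemma~\ref{lem_trap}, and we prove Theorem~\ref{thm_high}. From now on, all estimates hold for almost every cluster and all sufficiently large $N$. The constants $c,C>0$ depend only on $d,m,p,D$ and may change from line to line. We use the three scales
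\[
\ell=\log N,\qquad V=\lceil C_0\,\ell^{d/(d-1)}\rceil,\qquad T=\ell V,
\]
where $C_0$ is so large that (P1) applies to the connected subsets of $\Lambda$ with at least $V$ vertices.

\subsection{Upper bounds for the variance}

\begin{lemma}\label{lem_green}
For all $A\subset\Lambda$ and $x\in A$,
\[
G_A(x,x)\leq C\ell,\qquad \sum_yG_A(x,y)\leq C\big(T+|A|^{2/d}\big).
\]
Consequently the lowest eigenvalue of $\calL_A$ satisfies
\begin{equation}\label{FK}
\lambda_1(A)\geq c\,\big(T+|A|^{2/d}\big)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G=G_A(x,\cdot)$, extended by zero. Let $g_1\geq g_2\geq\cdots$ be its values on $A$, and put $g_v=0$ for $v>|A|$. For $0<t\leq g_1$ let $S_t=\{G\geq t\}$. The function $G$ decreases strictly along every edge leaving $S_t$. On the other hand, the sum of these decrements over the edges leaving a component of $S_t$ is the sum of $\calL G=\delta_x$ over that component. Hence $S_t$ is connected, it contains $x$, and the decrements over $\partial S_t$ add up to $1$. In particular $g_1=G(x)$, and $G$ changes by at most $1$ along any edge.

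Suppose that $|S_t|\geq v\geq V$. By (P1), $|\partial S_t|\geq cv^{1-1/d}$. At least half of the edges of $\partial S_t$ have decrement at most $2/|\partial S_t|$, and each vertex meets at most $2d$ edges. Therefore, if we lower $t$ by $Cv^{1/d-1}$, either $t$ becomes nonpositive or $S_t$ gains at least $cv^{1-1/d}$ vertices. Starting from $t=g_v$ and repeating this step $Cv^{1/d}$ times, we obtain $g_v-g_{2v}\leq Cv^{2/d-1}$. Thus
\begin{equation}\label{gv}
g_v\leq C\sum_{j\geq0:\ 2^jv\leq|A|}(2^jv)^{2/d-1},\qquad v\geq V.
\end{equation}
The sum has at most $C\ell$ terms, each at most $1$, so $g_V\leq C\ell$.

Next we compare $g_1$ with $g_V$. Let $K$ be a large constant. Choose a cube of side about $K\ell$ whose distance from $x$ is about $K\ell$. By (P3) and the Borel--Cantelli lemma, all such cubes contain at least $V$ points of $\calC$, for all $x\in\Lambda$. By (P2) and the Borel--Cantelli lemma, these points lie within graph distance $C\ell$ of $x$. At each of them $G\geq g_1-C\ell$. Hence $g_1\leq g_V+C\ell\leq C\ell$.

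Finally, \eqref{gv} gives
\[
\sum_vg_v\leq Vg_1+C\sum_{j\geq0}2^{j(2/d-1)}\big(2^{-j}|A|\big)^{2/d}\leq C\big(T+|A|^{2/d}\big).
\]
The largest eigenvalue of the nonnegative matrix $G_A$ is at most its largest row sum. This proves \eqref{FK}.
\end{proof}

\begin{lemma}\label{lem_heat}
The kernel $p_t$ of $e^{-t\calL_\Lambda}$ satisfies, for all $x\in\Lambda$,
\begin{equation}\label{heat}
p_t(x,x)\leq CV^{-1}e^{-ct/T}+Ct^{-d/2},\qquad t\geq4T.
\end{equation}
Moreover, for fixed real $s\geq1$,
\begin{equation}\label{power}
\calL_\Lambda^{-s}(x,x)\leq C_s
\begin{cases}
\ell^{s}V^{s-1}, & \text{if } 2s\leq d,\\
N^{2s-d}, & \text{if } 2s>d.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Put $f=p_t(x,\cdot)$ and $I(t)=\langle f,f\rangle=p_{2t}(x,x)$. Since $\sum f\leq1$, the set $A=\{f>I/4\}$ has at most $4/I$ points. The function $h=(f-I/4)_+$ satisfies $\langle h,h\rangle\geq I/2$. By \eqref{FK},
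\[
-I'=2\langle f,\calL f\rangle\geq2\langle h,\calL h\rangle\geq\frac{cI}{T+I^{-2/d}}.
\]
Integration gives
\[
T\log\frac{I(T)}{I(t)}+\frac d2\,I(t)^{-2/d}\geq c(t-T),\qquad t\geq T.
\]
One of the two terms on the left is at least half of the right side. Since $p_t(x,x)$ decreases in $t$, Lemma~\ref{lem_green} gives $I(T)\leq G_\Lambda(x,x)/(2T)\leq C/V$. This proves \eqref{heat}.

By \eqref{FK}, $\lambda_1(\Lambda)\geq cN^{-2}$. Together with \eqref{heat} at $t=N^2$, this gives $p_t(x,x)\leq CN^{-d}e^{-ct/N^2}$ for $t\geq N^2$. We split the integral
\[
\calL_\Lambda^{-s}(x,x)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}p_t(x,x)\,dt
\]
at $4T$ and at $N^2$. The first part is at most $C_sT^{s-1}G_\Lambda(x,x)$. Altogether,
\[
\calL_\Lambda^{-s}(x,x)\leq C_s\Big(T^{s-1}\ell+\frac{T^s}{V}+\int_{4T}^{N^2}t^{s-1-d/2}\,dt+N^{2s-d}\Big).
\]
The first two terms both equal $\ell^sV^{s-1}$. If $2s\leq d$, the last two are at most $C\ell$. If $2s>d$, all four are at most $C_sN^{2s-d}$.
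\end{proof}

\subsection{Traps}

\begin{lemma}\label{lem_trap}
There are at least $N^{1/4}$ functions $u_i\neq0$ with pairwise disjoint supports in $D_N$, and points $x_i$, such that
\begin{equation}\label{trap}
u_i(x_i)^2\geq c\,\ell^mV^{m-1}\langle u_i,\calL^mu_i\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\lfloor\varepsilon\ell\rfloor$ and $s=\lfloor r^{1/(d-1)}\rfloor$, where $\varepsilon>0$ is a small constant to be chosen. For a lattice point $z$ with $z_d=0$, define the lattice cubes
\[
Q_j=z+[0,s]^{d-1}\times[-a_j-s,-a_j],\qquad a_j=1+j(s+r),\quad 0\leq j\leq m.
\]
Join consecutive cubes by straight pipes of $r$ edges on the line $z+\mathbb{R}e_d$. Let $S$ be the set of vertices of the cubes and pipes, and let $o=z-e_d\in Q_0$. Let $F_z$ be the following event.
\begin{itemize}
\item[(i)] The edge $\{o,z\}$, the edges of the pipes, and all edges on the surfaces of the cubes are open.
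\item[(ii)] All other edges with exactly one endpoint in $S$ are closed.
\item[(iii)] In each $Q_j$, at least $\theta|Q_j|/2$ vertices are joined to the surface of $Q_j$ by open paths in $Q_j$.
\end{itemize}
Conditions (i) and (ii) prescribe the states of at most $C(s^{d-1}+r)\leq Cr$ edges. Condition (iii) depends on other edges. The expected number of vertices counted in (iii) is at least $\theta|Q_j|$, so (iii) holds in a given cube with probability at least $\theta/2$. Since $0<p<1$, we get $\mathbb{P}(F_z)\geq e^{-Cr}\geq N^{-1/4}$ for small $\varepsilon$.

Fix $\eta>0$ with $[-2\eta,2\eta]^d\subset D$. By (P4) and the ergodic theorem, at least $cN^{d-1}$ points $z\in[-\eta N,\eta N]^{d-1}\times\{0\}$ are joined to infinity in $\{x_d\geq0\}$. Among them we select at least $N^{3/4}$ points whose mutual distances in the maximum norm exceed $s+2$. The corresponding events $F_z$ depend on disjoint sets of edges, none of which lies in $\{x_d\geq0\}$. Given the configuration in this half-space, they are therefore independent. By Chernoff's bound and the Borel--Cantelli lemma, at least $N^{1/4}$ of them occur for all large $N$.

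Fix one such $z$, and let $H$ be the open component of $o$ in $S$. Then $H\subset D_N$, and $\{o,z\}$ is the only open edge leaving $H$. Moreover $|H\cap Q_j|\geq\theta s^d/2$ and $|H|\leq Cs^d$. Let $\mathcal{N}$ be the Laplacian of the finite graph $H$, without boundary conditions. Consider the functions on $H$ that equal a constant $b_j$ on each $H\cap Q_j$ and are linear along the pipes. They form a space of dimension $m+1$. Their Dirichlet energy is at most $4r^{-1}\sum b_j^2$, and their squared norm is at least $\frac12\theta s^d\sum b_j^2$. By the min-max principle, the lowest $m+1$ eigenvalues of $\mathcal{N}$ are at most $\mu=8/(\theta rs^d)$.

In the span of the corresponding eigenfunctions there is $u\neq0$ satisfying the $m$ linear conditions
\[
(\mathcal{N}^ju)(o)=0,\qquad 0\leq j\leq m-1.
\]
Extend all functions on $H$ by zero. If $w(o)=0$, the edge $\{o,z\}$ does not contribute to $\calL w$, and so $\calL w=\mathcal{N}w$ on all of $\calC$. By induction $\calL^mu=\mathcal{N}^mu$. At a point $x$ where $|u|$ is maximal, we obtain
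\[
\langle u,\calL^mu\rangle\leq\mu^m\langle u,u\rangle\leq\mu^m|H|\,u(x)^2\leq Cr^{-m}s^{-d(m-1)}u(x)^2.
\]
Since $r\geq c\ell$ and $s^d\geq cV$, this is \eqref{trap}.
\end{proof}

\subsection{Order of the maximum}

\begin{theorem}\label{thm_high}
Let $m\geq1$, $d\geq2m$, $p_c<p<1$, and $\gamma=\frac{m+1}{2}+\frac{(m-1)d}{2(d-1)}$. For almost every cluster and all large $N$,
\begin{align}
c(\log N)^{2\gamma-1}&\leq\max_x\Var\varphi_N(x)\leq C(\log N)^{2\gamma-1},\label{maxvar}\\
c(\log N)^{\gamma}&\leq\bfE M_N\leq C(\log N)^{\gamma}.\label{maxexp}
\end{align}
Moreover, for almost every cluster, $M_N/\bfE M_N\to1$ in probability.
\end{theorem}

\begin{proof}
Put $b^2=\ell^mV^{m-1}$, which has order $\ell^{2\gamma-1}$. The upper bound in \eqref{maxvar} follows from \eqref{dom} and \eqref{power}. The lower bound follows from \eqref{var} and Lemma~\ref{lem_trap}. Since $|D_N|\leq CN^d$, the standard bound for the maximum of finitely many Gaussian variables gives $\bfE M_N\leq Cb\sqrt{\ell}$.

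For $i\neq j$ we have $u_i(x_j)=0$. Taking $u=u_i$ in \eqref{var}, we get
\[
\Var\big(\varphi_N(x_i)-\varphi_N(x_j)\big)\geq cb^2 .
\]
There are at least $N^{1/4}$ points $x_i$. Sudakov's minoration \cite{LT} now gives $\bfE M_N\geq cb\sqrt{\ell}$, which completes the proof of \eqref{maxexp}. Finally, by Gaussian concentration \cite{LT}, the probability that $|M_N-\bfE M_N|>t\,\bfE M_N$ is at most $2e^{-ct^2\ell}$.
\end{proof}

\section{The scaling limit}

In this section $m\geq1$ and $d\geq2$ are arbitrary. We first convert (P5) into a statement on functions of $A_N$, and then we prove Theorem~\ref{thm_limit}.

\begin{definition}
We put $\Phi_N=\theta^{1/2}N^{d/2-m}\varphi_N$. The continuum clamped field $\Phi$ is the centred Gaussian field with
\[
\Var(\Phi,f)=\sup_{u\in H_0^m(D)}\big(2(u,f)_{L^2}-\|\mathcal{A}^{m/2}u\|_{L^2(\mathbb{R}^d)}^2\big),\qquad f\in L^2(\mathbb{R}^d).
\]
Thus the covariance of $\Phi$ is $\sigma^{-2m}$ times the Green's function of $(-\Delta)^m$ in $D$ with Dirichlet conditions.
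\end{definition}

\begin{lemma}\label{lem_spec}
Let $f,g\in C_c(\mathbb{R}^d)$. Let $F_N$ be uniformly bounded continuous functions on $[0,4dN^2]$ that converge locally uniformly to $F$. Then
\[
\langle f_N,F_N(A_N)g_N\rangle_N\to(f,F(\mathcal{A})g)_{L^2}.
\]
\end{lemma}

\begin{proof}
By polarization we may take $f=g$. By (P5), the Stieltjes transforms and the total masses of the spectral measures of $f_N$ converge to those of the spectral measure of $f$. Hence these measures converge weakly and are tight, and the claim follows.
\end{proof}

\begin{theorem}\label{thm_limit}
Let $m\geq1$, $d\geq2$ and $p_c<p<1$. For almost every cluster, the variables $\langle\Phi_N,f_N\rangle_N$ converge jointly in law to $(\Phi,f)$. Here $f$ runs over any finite family of continuous functions with compact support and indicator functions of cubes.
\end{theorem}

\begin{proof}
It suffices to prove the convergence of the variances. By \eqref{var},
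\begin{equation}\label{scaledvar}
\Var\langle\Phi_N,f_N\rangle_N=\sup_u\big(2\langle u,f_N\rangle_N-\langle u,A_N^mu\rangle_N\big),
\end{equation}
where $u$ is supported in $D_N$. Since $\lambda_1(\Lambda)\geq cN^{-2}$, we have $\langle u,A_N^mu\rangle_N\geq c\|u\|_N^2$ for such $u$. Hence \eqref{scaledvar} is at most $C\|f_N\|_N^2$, and by approximation we may assume $f\in C_c(\mathbb{R}^d)$.

We begin with the lower bound. Let $u\in C_c^\infty(D)$, $\delta>0$ and $k=\lfloor\delta N\rfloor$. For $\lambda=4dN^2\sin^2\alpha$ define
\[
q_N(\lambda)=\Big(\frac{\sin k\alpha}{k\sin\alpha}\Big)^{2m}.
\]
This is a polynomial in $\lambda$ of degree $m(k-1)$. Therefore $v_N=q_N(A_N)u_N$ is supported in $D_N$ if $\delta$ is small. On $[0,4dN^2]$ we have $0\leq q_N\leq1$ and $\lambda^mq_N^2\leq(4dN^2/k^2)^m$. Furthermore $q_N$ converges locally uniformly to $q(\lambda)=(\sin\beta/\beta)^{2m}$, where $\beta=\delta\sqrt{\lambda/(4d)}$. We insert $v_N$ in \eqref{scaledvar} and apply Lemma~\ref{lem_spec}:
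\[
\liminf_N\Var\langle\Phi_N,f_N\rangle_N\geq2(q(\mathcal{A})u,f)_{L^2}-\|\mathcal{A}^{m/2}q(\mathcal{A})u\|_{L^2}^2 .
\]
Letting $\delta\to0$ and then taking the supremum over $u$, we obtain the lower bound $\Var(\Phi,f)$.

For the upper bound, let $w^N$ be the maximizer in \eqref{scaledvar}. Then $\|w^N\|_N\leq C_f$. Every subsequence has a further subsequence along which $\langle w^N,h_N\rangle_N\to(w,h)_{L^2}$ for all $h\in C_c(\mathbb{R}^d)$, where $w\in L^2(\mathbb{R}^d)$ vanishes outside $\overline D$. Fix $K>0$ and put $F(\lambda)=\min(\lambda^m,K)$. For $g,h\in C_c(\mathbb{R}^d)$, expanding the square and using Lemma~\ref{lem_spec} gives
\[
\|F(A_N)g_N-h_N\|_N\to\|F(\mathcal{A})g-h\|_{L^2}.
\]
Choosing $h$ close to $F(\mathcal{A})g$, we conclude that $\langle w^N,F(A_N)g_N\rangle_N\to(w,F(\mathcal{A})g)_{L^2}$. Since $0\leq F(\lambda)\leq\lambda^m$,
\[
\langle w^N,A_N^mw^N\rangle_N\geq2\langle w^N,F(A_N)g_N\rangle_N-\langle g_N,F(A_N)g_N\rangle_N .
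\]
We let $N\to\infty$, then $g\to w$ in $L^2$, and then $K\to\infty$. This yields
\[
\liminf_N\langle w^N,A_N^mw^N\rangle_N\geq\|\mathcal{A}^{m/2}w\|_{L^2}^2 .
\]
In particular $w\in H^m(\mathbb{R}^d)$. Since $D$ is Lipschitz and $w$ vanishes outside $\overline D$, we have $w\in H_0^m(D)$. Thus the upper limit of \eqref{scaledvar} is at most $\Var(\Phi,f)$.
\end{proof}

\section{The maximum for $d<2m$}

Now let $2\leq d<2m$. The embedding $H^m(\mathbb{R}^d)\subset C^{1/4}(\mathbb{R}^d)$ gives $\Var(\Phi(x)-\Phi(y))\leq C|x-y|^{1/2}$. Hence $\Phi$ has a continuous version, which vanishes outside $D$. We compare $\Phi_N$ with its local averages in two lemmas, and then prove Theorem~\ref{thm_low}.

Put $P_\tau=e^{-\tau N^2\calL_\Lambda}$ and $\|u\|_{q,N}^q=(\theta N^d)^{-1}\sum|u|^q$. By \eqref{heat} and the Cauchy--Schwarz inequality, $p_t(x,y)\leq Ct^{-d/2}$ for $N\leq t\leq N^2$. Since $\sum_yp_t(x,y)\leq1$, H\"older's inequality gives
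\begin{equation}\label{smooth}
\|P_\tau u\|_\infty\leq C\tau^{-d/(2q)}\|u\|_{q,N},\qquad N^{-1}\leq\tau\leq1,\quad q\geq1.
\end{equation}
Next, $(1-e^{-a})^2\leq a^{1/4}$ for $a\geq0$. We apply \eqref{dom} and \eqref{power} with $s=m$ and with $s=m-\frac14>\frac d2$. For all $x\in\Lambda$ and $\tau>0$ we obtain
\begin{equation}\label{incr}
\Var\Phi_N(x)\leq C,\qquad \Var(\Phi_N-P_\tau\Phi_N)(x)\leq C\tau^{1/4}.
\end{equation}

\begin{lemma}\label{lem_sup}
For $0<\tau\leq1$ we have $\limsup_N\bfE\|\Phi_N-P_\tau\Phi_N\|_\infty\leq C\tau^{1/16}$.
\end{lemma}

\begin{proof}
Let $\tau_j=2^{-j}\tau$, and choose $J$ with $N^{-1}\leq\tau_J<2N^{-1}$. Then
\[
\Phi_N-P_\tau\Phi_N=(\Phi_N-P_{\tau_J}\Phi_N)+\sum_{j=1}^JP_{\tau_j}(\Phi_N-P_{\tau_j}\Phi_N).
\]
By \eqref{incr}, the expected maximum norm of the first term is at most $CN^{-1/8}\sqrt{\log N}$. For the $j$th summand we use \eqref{smooth} with $q=8d$, together with \eqref{incr} and the equivalence of Gaussian moments. Its expected maximum norm is at most $C\tau_j^{-1/16}\tau_j^{1/8}$. Summation over $j$ completes the proof.
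\end{proof}

For $0<\delta<1$, divide $\mathbb{R}^d$ into the half-open cubes $Q$ of the grid $\delta\mathbb{Z}^d$. Let $\Pi_\delta u$ be the function that equals the average of $u$ on each set $\calC\cap NQ$.

\begin{lemma}\label{lem_avg}
For $0<\delta<1$ we have $\limsup_N\bfE\|\Phi_N-\Pi_\delta\Phi_N\|_N\leq C\delta^{1/8}$.
\end{lemma}

\begin{proof}
Only finitely many cubes $Q$ meet $[-2,2]^d$. For each of them and for large $N$, (P3) provides a point of $\calC$ whose distance from $NQ$ is comparable to $\delta N$. By (P2), $\calC\cap NQ$ lies in a graph ball of radius $C\delta N$ about this point. We apply (P6) to these balls. The enlarged balls have bounded overlap, so
\[
\|u-\Pi_\delta u\|_N^2\leq C\delta^2\langle u,A_Nu\rangle_N\qquad\text{for all $u$ supported in }\Lambda .
\]
For $u=P_\delta\Phi_N$, the right side is at most $C\delta\|\Phi_N\|_N^2$ by the spectral theorem. Since $1-\Pi_\delta$ is an orthogonal projection,
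\[
\|\Phi_N-\Pi_\delta\Phi_N\|_N\leq\|\Phi_N-P_\delta\Phi_N\|_N+C\delta^{1/2}\|\Phi_N\|_N .
\]
The claim follows from \eqref{incr}.
\end{proof}

\begin{theorem}\label{thm_low}
Let $2\leq d<2m$ and $p_c<p<1$. For almost every cluster,
\[
\theta^{1/2}N^{d/2-m}M_N\ \longrightarrow\ \max_{\overline D}\Phi\qquad\text{in law.}
\]
\end{theorem}

\begin{proof}
The operator $P_\tau$ has a nonnegative kernel with row sums at most $1$, and $\max\Pi_\delta\Phi_N\geq0$. Therefore $P_\tau\Pi_\delta\Phi_N\leq\max\Pi_\delta\Phi_N$. With \eqref{smooth} for $q=2$, we get
\[
0\leq\max\Phi_N-\max\Pi_\delta\Phi_N\leq\|\Phi_N-P_\tau\Phi_N\|_\infty+C\tau^{-d/4}\|\Phi_N-\Pi_\delta\Phi_N\|_N .
\]
We apply Lemma~\ref{lem_sup} and Lemma~\ref{lem_avg}, and let first $\delta\to0$ and then $\tau\to0$. This gives
\begin{equation}\label{close}
\lim_{\delta\to0}\limsup_N\bfE\big|\max\Phi_N-\max\Pi_\delta\Phi_N\big|=0 .
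\end{equation}
For fixed $\delta$, Theorem~\ref{thm_limit} and (P5) show that $\max\Pi_\delta\Phi_N$ converges in law to the maximum of the averages of $\Phi$ over the cubes $Q$. Since $\Phi$ is continuous, this maximum tends to $\max_{\overline D}\Phi$ almost surely as $\delta\to0$. Together with \eqref{close}, this proves the theorem.
\end{proof}

\section{Conclusion}
We have determined the scaling limit of the clamped $m$th-Laplace field on a supercritical percolation cluster, and the order of its maximum, for every order, dimension and $p_c<p<1$. Below the critical dimension, the maximum is governed by the continuum field. From the critical dimension on, it has the order $(\log N)^\gamma$ produced by chains of droplets. For $m\geq2$ this exceeds the log-correlated order $\log N$, however close $p$ is to $1$. Whether $M_N/(\log N)^\gamma$ converges to a constant remains open.

\end{document}
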